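\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{main}{Theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathsf D}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\zz}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\HH}{\mathrm H}
\newcommand{\Var}{\mathcal V\mathrm{ar}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\In}{\mathrm{In}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\coev}{coev}

\title{Rozansky--Witten models as\\ three-dimensional extended TQFTs}
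\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We associate a three-dimensional TQFT, extended to the circle, to every smooth complex symplectic variety $X$. It takes values in the 2-category of varieties and 2-periodic Fourier--Mukai kernels, and it has the state spaces predicted by Rozansky and Witten. If $X$ is proper, it is defined on all bordisms with $p_1$-structure. Otherwise it is defined on those bordisms whose components all have outgoing boundary. Brunner, Carqueville and Roggenkamp obtained these state spaces for $X=T^*\C^n$ from a theory truncated to two dimensions. We remove both the truncation and the restriction on the target. We extend the truncated theory to the point for every $X$; for the untruncated theory this remains open.
\end{abstract}

\tableofcontents

\section{Introduction and summary}

The two introductions below can be read separately.

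\subsection{Introduction for physicists}

The Rozansky--Witten model \cite{RW} is a topological twist of the three-dimensional $\mathcal N=4$ sigma model with holomorphic symplectic target $X$. Canonical quantisation on a surface of genus $g$ gives the space
\[
\HH^\bullet\big(X,(\textstyle\bigwedge^\bullet\Omega_X)^{\otimes g}\big),
\]
with one exterior algebra of fermionic zero modes for each handle. The path integral should assign a linear map between such spaces to every three-dimensional bordism, compatibly with gluing. For free hypermultiplets, $X=T^*\C^n$, Brunner, Carqueville and Roggenkamp \cite{BCR} derived the state spaces from the cobordism hypothesis. Their theory is truncated: it knows the state spaces up to isomorphism, but no amplitudes between them.

Here we construct the amplitudes for every algebraic target, flat or curved, compact or not. There are three ingredients. First, the curvature of $X$ supplies the structure constants of a Lie algebra. Wilson graphs are therefore computed as in perturbative Chern--Simons theory, and the series terminate. Second, Dehn surgery is an integral over fermionic zero modes. Third, when a 3-manifold is cut along a sphere, the two sides acquire separate bosonic zero modes, tied together by a delta function on the diagonal of $X\times X$. If the sphere does not separate, this delta function gets restricted to the diagonal. The resulting operator is the one produced by a surgery loop, and this identity makes gluing consistent.

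The framing anomaly acts by an invertible local operator, which we do not assume to be a number. For non-compact $X$ the only missing operation is the final integration over $X$. Amplitudes then exist as long as each component of spacetime has an outgoing boundary.

\medskip
Section~\ref{sec:ribbon} develops the calculus of line operators and proves invariance under handle slides. Section~\ref{sec:tqft} constructs the TQFT, extends it to the circle, and compares it with \cite{BCR}. Two computations with the diagonal of $X$ are deferred to Appendix~\ref{app}.

\subsection{Introduction for mathematicians}

The main theorem of \cite{BCR} attaches to $T^*\C^n$ a fully extended two-dimensional TQFT. Its target is a truncation of the affine part of the 3-category proposed in \cite{KRS,KR}, and its values on closed surfaces are the isomorphism classes of the Rozansky--Witten state spaces. The authors expect that other targets can be treated too, and that compact ones give three-dimensional theories, including mapping class group representations.

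To state our result we fix some notation. For a smooth variety $Y$, let $\D(Y)$ be the category of bounded complexes of quasi-coherent sheaves with morphisms $\bigoplus_k\Ext^{2k}$. Thus $\D(\mathrm{pt})$ is equivalent to the category of super vector spaces. Let $\Var$ be the symmetric monoidal 2-category of smooth varieties with Hom categories $\D(Y\times Y')$, composed by convolution; compare \cite{CW,Ba}. Let $\Bord_{3,2,1}$ be the 2-category of closed 1-manifolds, surfaces, and 3-bordisms with corners, all oriented and with $p_1$-structure. Its sub-2-category $\Bord^{\rm nc}_{3,2,1}$ contains only those 3-bordisms in which every component meets the target surface.

\begin{main}
Let $X$ be a connected smooth complex algebraic variety with a symplectic form, and put $\LL=\bigoplus_k\Omega_X^k[k]$.
\begin{enumerate}
\item[(i)] There is a symmetric monoidal 2-functor $\zz_X\colon\Bord^{\rm nc}_{3,2,1}\to\Var$ with $\zz_X(S^1)=X$. It sends a connected surface of genus $g$ with $b$ boundary circles to the push-forward of $\LL^{\otimes g}$ along the diagonal $X\to X^b$. In particular,
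\[
\zz_X(\Sigma_g)\cong\HH^\bullet(X,\LL^{\otimes g}).
\]
\item[(ii)] $\zz_X$ extends to all of $\Bord_{3,2,1}$ if and only if $X$ is proper.
\item[(iii)] The truncation of $\zz_X$ to isomorphism classes of kernels extends to a fully extended oriented two-dimensional TQFT, with values in the 2-category $\mathcal C_X$ of Section~\ref{sec:point}.
\end{enumerate}
\end{main}

This is proved in Theorem~\ref{thm:circle} and Proposition~\ref{prop:point}. On closed surfaces the theory also accommodates Wilson lines coloured by arbitrary perfect complexes (Theorem~\ref{thm:wilson}). Projective K3 surfaces, for example, give TQFTs in Atiyah's sense with values in super vector spaces.

A theory as in (i) and (ii), for compact $X$ and with the derived category on the circle, was announced by Roberts, Sawon and Willerton \cite{Ro,RoW}. We know of no published construction, and the existence of a three-dimensional functor is listed as open in \cite{BCFR}. The closest results are the following. Roberts and Willerton \cite{RoW}, building on Kapranov \cite{Ka} and Markarian \cite{Ma}, made the derived category into a ribbon category. Sawon \cite{Sa} obtained state vectors for certain 3-manifolds with connected boundary from the Murakami--Ohtsuki theory \cite{MO}, which satisfies only modified TQFT axioms. Banks \cite{Ba} constructed the truncated $(1+1)$-dimensional theory. The work \cite{BCFR} adds defects to \cite{BCR}, and Riva \cite{Ri} constructs truncated theories in a commutative approximation to the 3-category. For recent work on boundary conditions and line operators see \cite{Yi,SV}.

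Several of our tools are borrowed. Surgery on the Kontsevich integral goes back to \cite{LMO} and was related to Rozansky--Witten theory in \cite{HT}. Uncoloured loops and integrals are used as in \cite{Ly,DGGPR}. Testing a bordism against all its closures is the universal construction of \cite{BHMV}, and non-compact theories are built by related methods in \cite{CGPV}. The self-intersection of the diagonal underlies Markarian's proof of the Riemann--Roch theorem \cite{Ma}. We use this self-intersection to define the surgery integral, and we work in families so that circles can be labelled by the structure sheaf of the diagonal.

We fall short of the full expectation of \cite{BCR}, namely a three-dimensional theory extended to the point with values in the 3-category of \cite{KR}. Part (iii) is a formal consequence of (i), and $\mathcal C_X$ models only the surface defects built from diagonals. We do not prove that $\zz_X$ is unique, nor do we compare it with Feynman integrals.

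\section{Ribbon categories of Rozansky--Witten models}\label{sec:ribbon}

Section~\ref{sec:lines} recalls the ribbon category of line operators, and Section~\ref{sec:frob} describes the Frobenius structure on its cohomology. In Sections~\ref{sec:graphs} and~\ref{sec:slides} we evaluate graphs in $S^3$ and find the label for surgery components.

Varieties are separated and of finite type over $\C$, and all functors are derived. We fix $X$, of dimension $2n$, with symplectic form $\sigma$. We work over an auxiliary smooth variety $S$, which the reader may take to be a point until Section~\ref{sec:circle}. Write
\[
\pi\colon X\times S\to S,\qquad \Gamma=\pi_*\colon\D(X\times S)\to\D(S),
\]
and $\one$ for the structure sheaf. Objects on $X$ are tacitly pulled back to $X\times S$. All constructions commute with flat base change in $S$. Identities written with elements stand for identities of morphisms.

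\subsection{Line operators}\label{sec:lines}

Put $\g=T_X[-1]$. We use the following facts from \cite{Ka,Ma} and \cite[Sect.\,6, 8]{RoW}. The Atiyah class along $X$ is induced by a morphism of kernels on $X\times X$, so it is defined over any $S$.
\begin{enumerate}
\item[(A1)] The Atiyah class is a natural morphism $\rho_E\colon\g\otimes E\to E$ of degree zero. It obeys the Leibniz rule and vanishes on pull-backs from $S$. The morphism $\rho_\g$ is a Lie bracket, and $\rho_E$ is an action, which we call \emph{canonical}.
\item[(A2)] The form $\sigma$ is an invariant symmetric perfect pairing on $\g$. Its inverse $t\colon\one\to\g\otimes\g$ has degree two.
\item[(A3)] The Poincar\'e--Birkhoff--Witt product makes $U=\operatorname{Sym}\g=\bigoplus_k\bigwedge^kT_X[-k]$ the enveloping Hopf algebra of $\g$. The antipode $u\mapsto\bar u$ is $(-1)^k$ on the $k$-th summand. The canonical action on $U$ is the adjoint action.
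\item[(A4)] Take $S=X$, let $P=\OO_\Delta$, and let $q\colon X\times S\to X$ forget the parameter. Then the canonical action on $P$ induces an isomorphism $U\to q_*(P\otimes P^\vee)$.
\end{enumerate}
Note that $\LL=U^\vee$. For an action $\rho$ on $E$ let $\rho^\#\colon E\to\g^\vee\otimes E$ be its transpose. For $u\colon\one\to U$ let $u_E$ denote its action on $E$.

\begin{lemma}\label{lem:vanish}
For every perfect complex $E$ we have $\Gamma(\rho_E^\#)=0$ and $\Gamma(\rho_E)=0$.
\end{lemma}
\begin{proof}
The first map is adjoint to the composite of the counit $\pi^*\Gamma(E)\to E$ with $\rho_E^\#$. By naturality this factors through $\rho^\#_{\pi^*\Gamma(E)}=0$. Next, contract $\rho^\#_{\g\otimes E}$ over $\g^\vee\otimes\g$. By the Leibniz rule the result is $\rho_E$ up to a term containing the trace of the adjoint action. That trace vanishes by (A2). So $\rho_E$ factors through $\rho^\#_{\g\otimes E}$.
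\end{proof}

Between finite sums of shifted vector bundles on $X$, morphisms are sums of classes in groups $\HH^j(X,\mathcal Hom(V,V'))$. Those with $j>0$ form a nilpotent tensor ideal $\n$, and we write $\equiv$ for congruence modulo $\n$. A morphism which is invertible modulo $\n$ is invertible. The bracket lies in $\n$, so modulo $\n$ the algebra $U$ is the exterior algebra. We put $A=\HH^{\rm even}(X,\OO_X)$, the endomorphism ring of $\one\in\D(X)$.

Let $\M$ be the category of perfect complexes on $X\times S$ with a $\g$-action of degree zero, not necessarily the canonical one, and $\g$-linear morphisms. It contains the regular module $U_{\rm reg}$. Canonical modules form a full subcategory, and we use the canonical action unless another is specified.

Fix a Drinfeld associator $\Phi$. By the construction of Drinfeld and Cartier (see \cite{KT} and \cite[Sect.\,9]{RoW}), $\M$ is a ribbon category with its original tensor functor. The associator is $\Phi(t_{12},t_{23})$, and the braiding is the flip times $e^{t/2}$. The twist is $e^{C/2}$, where $C$ is the image of $t$ in $U$. Cups and caps differ from the original ones by automorphisms, so a pairing is perfect in $\M$ if and only if it is perfect in $\D(X\times S)$.

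The Reshetikhin--Turaev evaluation of a coloured ribbon graph is its Kontsevich integral. It is a sum over chord diagrams on the abstract graph, with coefficients independent of the colours, in which each chord inserts $t$. The chordless term is the evaluation in the symmetric category. All these series terminate, because $d$ chords contribute degree $2d$.

\subsection{Frobenius structure}\label{sec:frob}

Let $\mu\colon\Gamma(E)\otimes\Gamma(F)\to\Gamma(E\otimes F)$ be the cup product. The Gysin morphism of the diagonal gives a map in the other direction.

\begin{proposition}\label{prop:frob}
There are morphisms $\delta_{E,F}\colon\Gamma(E\otimes F)\to\Gamma(E)\otimes\Gamma(F)$, natural in perfect complexes $E$ and $F$, and a morphism $\ell\colon\one\to U$ on $X$, with the following properties.
\begin{enumerate}
\item[(F1)] $\delta$ is coassociative and cocommutative, and $\delta_{E,F\otimes F'}\circ\mu=(1\otimes\mu)\circ(\delta_{E,F}\otimes1)$.
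\item[(F2)] $x\ell=0=\ell x$ for $x\in\g$, and $\bar\ell=\ell$. Modulo $\n$, $\ell$ is a non-zero constant multiple of $(\sigma^{-1})^n$.
\item[(F3)] $\mu\circ\delta_{E,F}=\Gamma(\ell_E\otimes1_F)$.
\item[(F4)] If $X$ is proper, $\delta$ has a counit $\int\colon\Gamma(\one)\to\one$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app}. Suppose $\zeta\in A$ is a non-zero constant plus a nilpotent. By naturality of $\delta$, the properties persist if we multiply $\delta$ and $\ell$ by $\zeta$ and precompose $\int$ with $\zeta^{-1}$. We use this freedom in Section~\ref{sec:slides}.

\subsection{Graphs}\label{sec:graphs}

By a \emph{graph} we mean a ribbon graph with two kinds of pieces. Its \emph{Wilson} edges and coupons are coloured by objects and morphisms of $\M$. In addition it may have uncoloured coupons, called \emph{nodes}, and uncoloured edges, called \emph{red loops}. All edges at a node are attached to its top side. The two ends of a red loop are adjacent on one node. The \emph{type} $Y_v$ of a node $v$ is a bracketed tensor product, with one factor $\LL$ for each red loop and one factor $E$ or $E^\vee$ for each end of a Wilson edge of colour $E$.

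Let $G\subset S^3$ be a graph. Choose disjoint framed arcs, called \emph{tails}, from the bottom sides of the nodes to a ball disjoint from $G$. Removing the ball, we view $G$ as a ribbon graph in the upper half-space with its tails ending in a row on the boundary. For $R\in\M$ let $i_R\colon R^\vee\otimes R\to\LL$ be the matrix coefficient map, which is $\g$-linear. Call a morphism $\bigotimes_vY_v\to\one$ \emph{negligible} if it is a sum of morphisms each of which factors through $\rho^\#_{Y_v}\otimes1$ for some $v$.

\begin{lemma}\label{lem:J}
There is a unique $J(G)\colon\bigotimes_vY_v\to\one$ with the following property. If the red loops are coloured by any $R_1,\dots,R_k\in\M$, then $G$ evaluates to $J(G)\circ(i_{R_1}\otimes\dots\otimes i_{R_k}\otimes1)$. Modulo negligible morphisms, $J(G)$ depends only on the isotopy class of $G$. Here different orders of the nodes are compared by the symmetric flip.
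\end{lemma}
\begin{proof}
In each chord diagram, $R_j$ enters only through a matrix coefficient of the product of the elements of $\g$ inserted along the $j$-th loop. Forming this product in $U$ and pairing it with $\LL$ defines $J(G)$. It is unique because $i_{U_{\rm reg}}$ has the right inverse $f\mapsto f\otimes1$ in $\D(X\times S)$.

As $i_R$ is $\g$-linear, the tail of $v$ can be treated as a strand of colour $Y_v$. A diagram with a chord ending on a tail is negligible, since the lowest endpoint on that tail can be applied first. Two systems of tails are related by isotopies, crossing changes involving a tail, changes of framing of a tail, and changes of order and bracketing at the bottom. Apart from the flip, these moves affect only diagrams with a chord ending on a tail.
\end{proof}

A \emph{label} for a node is a morphism $\one\to Y_v$ in $\M$. Precomposing with it kills the negligible terms at $v$. A labelled node is therefore insensitive to its tail and behaves like an ordinary coupon.

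A \emph{model handlebody} $H$ is a cube with 1-handles and coloured marked points placed in a row on its top face, the two feet of each handle being adjacent. Its \emph{standard graph} $G_H$ has one node at the bottom, one red loop through each handle, and a vertical Wilson edge to each marked point. Write $Y_H$ for the type of this node.

\begin{lemma}\label{lem:handlebody}
Let $G\subset H$ be a graph ending at the marked points, with tails running to the bottom face. There is a morphism $f_G\colon\bigotimes_{v\in G}Y_v\to Y_H$ in $\M$ such that
\[
J(G\cup G')=J(G_H\cup G')\circ(f_G\otimes1)
\]
for every embedding $H\subset S^3$ and every graph $G'$ in the complement which completes $G$. Here the tails of $G$ are continued in parallel from the bottom face.
\end{lemma}
\begin{proof}
Arrange that $G$ meets each handle in parallel strands, and colour the red loops. Replace the strands in the $j$-th handle by one strand, whose colour $Q_j$ is the tensor product of their colours. Let $f$ be the evaluation of the part in the cube, composed with the maps $i_{Q_j}$. By Lemma~\ref{lem:J} for $G_H\cup G'$, the coloured graph $G\cup G'$ is evaluated by precomposing $J(G_H\cup G')$ with $f$ and with the matrix coefficient maps of $G'$.

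Composing with $i_{Q_j}$ closes up the strands in the $j$-th handle and inserts on them the iterated coproduct of a variable element of $U$, with antipodes on reversed strands. So in each chord diagram for $f$, the colour of a red loop of $G$ again enters only through a matrix coefficient of a product in $U$. Hence $f=f_G\circ(\bigotimes i_{R}\otimes1)$ for some $f_G$ independent of the colours. The uniqueness argument of Lemma~\ref{lem:J} shows that $f_G$ is $\g$-linear and satisfies the stated identity.
\end{proof}

A tangle of $k$ arcs has a universal invariant $\one\to U^{\otimes k}$, obtained by multiplying along each arc. Modulo $\n$ all chords commute and $\Phi$ becomes trivial. The invariant is then
\begin{equation}\label{eq:gauss}
\exp\Big(\tfrac12\sum_{i,j}l_{ij}\,t_{ij}\Big),
\end{equation}
where $(l_{ij})$ is the linking matrix. For two 0-framed arcs with linking number $\pm1$ this is $e^{\pm t}$. As a map $\LL\to U$, the element $e^{\pm t}$ is $\pm\bigwedge^k\sigma^{-1}$ on the $k$-th summand, so it is invertible. This proves the following form of modularity.

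\begin{lemma}\label{lem:modular}
\begin{enumerate}
\item[(i)] Two clasped red loops give a perfect pairing $\omega\colon\LL\otimes\LL\to\one$.
\item[(ii)] A red loop encircling a vertical strand acts on its colour through an isomorphism $\mathfrak d\colon\LL\to U$ independent of that colour.
\item[(iii)] A red loop clasping a cup of colour $Q$ gives an isomorphism $\LL\to U$ followed by the action map $U\to Q\otimes Q^\vee$.\qed
\end{enumerate}
\end{lemma}

\subsection{Handle slides}\label{sec:slides}

Put $\Lambda=\mathfrak d^{-1}\circ\ell\colon\one\to\LL$. An oriented framed knot becomes a \emph{surgery component} of a graph if we regard it as a red loop on a node labelled by $\Lambda$. By definition,
\begin{equation}\label{eq:encircle}
\text{a 0-framed surgery unknot around a strand of colour $Q$ acts as $\ell_Q$.}
\end{equation}
By cabling, the same holds for several strands and the tensor product of their colours.

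Let $d_\pm\in A$ be the value of the surgery unknot with framing $\pm1$. By (F2) and \eqref{eq:gauss}, $\Lambda$ is congruent to a non-zero constant multiple of $\sigma^n$. Pairing it with $e^{\pm C/2}$ gives $d_\pm\equiv(\pm1)^nc$ for some $c\in\C^\times$. Elements of $A$ of this form have roots of all orders. We rescale $\delta$, $\ell$ and $\Lambda$ by a square root of $(d_+d_-)^{-1}$, and then choose $\kappa\in A$ with
\begin{equation}\label{eq:kappa}
d_\pm=\kappa^{\pm3}.
\end{equation}

\begin{proposition}\label{prop:slide}
The class of $J(G)$ is unchanged if a surgery component $K$ is reversed, or if any other edge of $G$ is slid over $K$.
\end{proposition}
\begin{proof}
Consider a slide. After colouring the red loops other than $K$, we may assume that the edge is a Wilson edge of some colour $R\in\M$. The move takes place in a solid torus $H$ with core $K$ and two marked points. By Lemma~\ref{lem:handlebody}, the graphs before and after the move are represented by two labels $f,f'\colon\one\to\LL\otimes R\otimes R^\vee$. It suffices to show that $f=f'$.

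Since $\omega$ is perfect, we may test this by embedding $H$ as an unknotted, untwisted solid torus and clasping it with a red loop. By Lemma~\ref{lem:J} we may give that loop an arbitrary colour $Q\in\M$. Now $K$ is a 0-framed unknot around $Q$, so it can be replaced by the coupon $\ell_Q$. After the slide, the $R$-edge also runs once around $Q$. But (F2) gives
\[
e^{t}\circ(1_R\otimes\ell_Q)=1_R\otimes\ell_Q,
\]
so we may switch a crossing between $R$ and $Q$. This undoes the slide.

For reversal we use the same test without $R$. The reversed loop acts on $Q$ as the transpose of $\ell_{Q^\vee}$, which is $\bar\ell_Q=\ell_Q$.
\end{proof}

\section{Extended TQFTs}\label{sec:tqft}

We define invariants of closed 3-manifolds in Section~\ref{sec:closed} and deduce a TQFT over $S$ in Section~\ref{sec:states}. Varying $S$ gives the extension to the circle in Section~\ref{sec:circle}. Section~\ref{sec:point} returns to the truncated setting. From now on all Wilson colours carry the canonical action.

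\subsection{Partition functions}\label{sec:closed}

Manifolds are compact and oriented and carry $p_1$-structures, for which we refer to \cite{BHMV}. Such a structure on the boundary of a manifold of dimension at most three extends over the interior. On a connected 3-manifold the extensions form a $\Z$-torsor. If $M=\partial W$ is a closed 3-manifold, the integer
\[
s(M)=3\sign(W)-p_1(W)
\]
is independent of the oriented 4-manifold $W$. Here $p_1(W)$ is the relative Pontryagin number, which is additive under gluing.

Let $M$ be closed and connected, with a graph $G$. Present it by surgery on a framed link $L\subset S^3\setminus G$ with trace $W_L$. Regard $L$ as a union of surgery components and set
\begin{equation}\label{eq:JM}
J(M)=\kappa^{s(M)-3\sign(W_L)}J(L\cup G)=\kappa^{-p_1(W_L)}J(L\cup G).
\end{equation}

Declare each node of $G$ to be a \emph{source} or a \emph{sink}. Using the duality of the symmetric category, transpose $J(M)$ to a morphism
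\[
J^{\rm t}(M)\colon\bigotimes_{\text{sources}}Y_v\to\bigotimes_{\text{sinks}}Y_v^\vee .
\]
Call $M$ \emph{admissible} if it contains a sink or if $X$ is proper. In that case define
\begin{equation}\label{eq:bracket}
\langle M\rangle=\delta\circ\Gamma(J^{\rm t}(M))\circ\mu\colon\ \bigotimes_{\text{sources}}\Gamma(Y_v)\to\bigotimes_{\text{sinks}}\Gamma(Y_v^\vee).
\end{equation}
Here $\mu$ and $\delta$ are iterated. If there are no sources, $\mu$ is the unit, and if there are no sinks, $\delta$ is $\int$. A disconnected manifold is admissible if its components are, and its invariant is the tensor product of theirs.

\begin{lemma}\label{lem:surgery}
The morphism $\langle M\rangle$ is well defined. Suppose that a connected piece $N\subset M$ is replaced by the result $N'$ of surgery on a link $L_0\subset N\setminus G$, keeping the $p_1$-structure on $\partial N$. This has the same effect as adding $L_0$ to $G$ as surgery components and multiplying by $\kappa^m$, where $m$ depends only on $N$, $L_0$ and $N'$.
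\end{lemma}
\begin{proof}
By Kirby's theorem for manifolds with graphs \cite[Ch.\,II]{Tu}, \cite{Rk}, two presentations are related by isotopies, blow-ups, and slides of link components and edges over link components. So \eqref{eq:kappa} and Proposition~\ref{prop:slide} show that $J(M)$ is well defined modulo negligible morphisms.

A negligible term at a source contributes zero to \eqref{eq:bracket}, by naturality of $\mu$ and $\Gamma(\rho^\#)=0$. A negligible term at a sink transposes to a morphism factoring through $\rho_{Y_v^\vee}\otimes1$. It contributes zero by naturality of $\delta$ and $\Gamma(\rho)=0$.

For the last claim, choose a presentation of $M$ and add $L_0$ to it. By additivity, the exponent in \eqref{eq:JM} changes by minus the relative Pontryagin number of the trace of the surgery on $N$.
\end{proof}

Suppose that an embedded sphere meets $G$ only in a vertical segment of one source $v$ of type $Y'\otimes Y''$, with the edges of $Y'$ on one side and those of $Y''$ on the other. Cut along the sphere and glue in two balls. The result $M_{\rm cut}$ has two sources $v'$ and $v''$, of types $Y'$ and $Y''$, in place of $v$. We choose the $p_1$-structures on the balls so that the trace of this operation has relative Pontryagin number zero. The trace is a 1-handle attachment, so then $s(M_{\rm cut})=s(M)$.

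\begin{lemma}\label{lem:cut}
If $M_{\rm cut}$ is admissible, then $\langle M\rangle=\langle M_{\rm cut}\rangle\circ(\delta_{Y',Y''}\otimes1)$.
\end{lemma}
\begin{proof}
We may assume that $M$ is connected. Suppose first that the sphere separates, so that $M_{\rm cut}=M'\sqcup M''$. Place presentations of $M'$ and $M''$ side by side, with $v'$ next to $v''$. Joining these two nodes gives a presentation of $M$, and the signatures add. Let $V'$ and $V''$ be the products of the types of the other nodes. Then $J(M)$ is $J(M')\otimes J(M'')$ precomposed with the rebracketing
\[
V'\otimes((Y'\otimes Y'')\otimes V'')\to(V'\otimes Y')\otimes(Y''\otimes V'').
\]
Every non-constant term of $\Phi$ involves both of its variables. Hence every non-constant term of this rebracketing has a chord ending on $V'$ or $V''$, and is negligible.

Now write the iterated coproduct in \eqref{eq:bracket} as the coproduct separating the sinks of $M'$ from those of $M''$, followed by the coproducts on each side. This uses (F1), and (F4) if one side has no sinks. Move the first coproduct past $J^{\rm t}(M')\otimes J^{\rm t}(M'')$ by naturality, and past $\mu$ by (F1). It becomes $\delta_{Y',Y''}$, as claimed.

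Suppose next that the sphere does not separate. Take a presentation of $M_{\rm cut}$ with $v'$ next to $v''$. A presentation of $M$ is obtained by joining these nodes and adding a 0-framed unknot around the edges of $Y'$. The signature does not change. By \eqref{eq:encircle},
\[
J(M)=J(M_{\rm cut})\circ(\ell_{Y'}\otimes1_{Y''}\otimes1).
\]
By (F3), $\Gamma(\ell_{Y'}\otimes1_{Y''})=\mu\circ\delta_{Y',Y''}$. The claim follows from associativity of $\mu$.
\end{proof}

\subsection{State spaces}\label{sec:states}

Let $\Bord_{3,2}(S)$ be the category of closed surfaces with signed, framed marked points coloured by perfect complexes on $X\times S$. Its morphisms are bordisms containing Wilson graphs, up to diffeomorphism and homotopy of $p_1$-structures. If $X$ is not proper, we require each component of a bordism to have outgoing boundary.

For each connected marked surface choose a model handlebody bounding it, with its standard graph and with the node declared a source. For a general $\Sigma$ let $H_\Sigma$ be the disjoint union of the handlebodies of its components.

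A \emph{vector} for $\Sigma$ is a 3-manifold $N$ with boundary $\Sigma$, containing a graph whose nodes are all sources. A \emph{covector} is a 3-manifold $N'$ with boundary $-\Sigma$, containing a graph whose nodes are all sinks. If $X$ is not proper, we require that $N$ has no closed components and that each component of $N'$ contains a sink. Then $N'\cup N$ is admissible. Write $\In(N)=\bigotimes_{v\in N}\Gamma(Y_v)$.

\begin{proposition}\label{prop:reduce}
For each vector $N$ there is a unique morphism $z_N\colon\In(N)\to\In(H_\Sigma)$ such that
\[
\langle N'\cup N\rangle=\langle N'\cup H_\Sigma\rangle\circ z_N
\quad\text{for all covectors }N'.
\]
\end{proposition}
\begin{proof}
\emph{Uniqueness.} Embed a model handlebody $H$ in $S^3$ in the standard way. In its complement $H^*$ place a sink which is the mirror image of the node of $G_H$. Join corresponding Wilson ends and clasp corresponding red loops, in nested fashion. Up to a power of $\kappa$, the morphism $J(H^*\cup H)$ is a nested composite in $\M$ of evaluations and copies of $\omega$. It is therefore a perfect pairing, and $\langle H^*\cup H\rangle$ is invertible. Doing this for each component gives a covector $H_\Sigma^*$, and necessarily
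\begin{equation}\label{eq:z}
z_N=\langle H_\Sigma^*\cup H_\Sigma\rangle^{-1}\circ\langle H_\Sigma^*\cup N\rangle .
\end{equation}

\emph{Existence.} We replace the components of $N$ one at a time, by moves which do not depend on the rest of $N'\cup N$. A closed component occurs only for proper $X$ and contributes its invariant. So consider a component with $r\geqslant1$ boundary surfaces, and let $H_1,\dots,H_r$ be their handlebodies.

By the Lickorish--Wallace theorem relative to the boundary \cite{Rk}, this component is obtained by surgery on a link in the connected sum $H_1\#\cdots\#H_r$. By Lemma~\ref{lem:surgery} we may replace it by this connected sum, containing some graph $G$, at the cost of a fixed power of $\kappa$.

The connected sum is obtained from the boundary connected sum $H=H_1\natural\cdots\natural H_r$ by attaching 2-handles along the boundaries of the $r-1$ separating discs. By general position we can push $G$ off these handles into $H$, which is a model handlebody with $Y_H=Y_{H_1}\otimes\dots\otimes Y_{H_r}$. The ambient closed manifold has a surgery presentation with link disjoint from $H$. So Lemma~\ref{lem:handlebody} lets us replace $G$ by $G_H$. The cost is precomposition with $\Gamma(f_G)\circ\mu$, where the labels $\Lambda$ have been inserted into $f_G$.

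Each separating disc forms a sphere with the core of its 2-handle, and this sphere meets $G_H$ only in the node. Cut along these spheres by Lemma~\ref{lem:cut}. The manifolds that arise are admissible, because each $H_j$ is glued to a component of $N'$. We end with $H_1\sqcup\dots\sqcup H_r$; any discrepancy of $p_1$-structures can be absorbed in the first step. The component thus contributes
\begin{equation}\label{eq:recipe}
\kappa^m\,\delta\circ\Gamma(f_G)\circ\mu
\end{equation}
to $z_N$, for some $m$ independent of $N'$.
\end{proof}

\begin{theorem}\label{thm:wilson}
Setting $\zz_S(\Sigma)=\In(H_\Sigma)$ and $\zz_S(W)=z_{W\cup H_\Sigma}$ for $W\colon\Sigma\to\Sigma'$ defines a symmetric monoidal functor
\[
\zz_S\colon\Bord_{3,2}(S)\to\D(S),
\]
compatible with flat base change. For a connected surface of genus $g$ with positive marked points $E_1,\dots,E_k$,
\[
\zz_S(\Sigma)\cong\Gamma(\LL^{\otimes g}\otimes E_1\otimes\dots\otimes E_k).
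\]
Negative marked points contribute the dual colours.
\end{theorem}
\begin{proof}
The condition on outgoing boundaries ensures that gluing a bordism to a vector gives a vector, and gluing it to a covector gives a covector. For bordisms $W\colon\Sigma\to\Sigma'$ and $W'\colon\Sigma'\to\Sigma''$ and a covector $N'$, we therefore have
\begin{align*}
\langle N'\cup W'\cup W\cup H_\Sigma\rangle
&=\langle N'\cup W'\cup H_{\Sigma'}\rangle\circ\zz_S(W)\\
&=\langle N'\cup H_{\Sigma''}\rangle\circ\zz_S(W')\circ\zz_S(W).
\end{align*}
By uniqueness, $\zz_S$ preserves composition, and it preserves identities for the same reason. Formula \eqref{eq:z} shows that it respects disjoint unions, their symmetry, and base change.
\end{proof}

If $H'$ is another choice of handlebodies for $\Sigma$, then $z_{H'}$ is invertible. Indeed, Proposition~\ref{prop:reduce} with the two choices exchanged provides an inverse. So we may choose handlebodies freely when checking that a map is an isomorphism.

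\subsection{Extension to the circle}\label{sec:circle}

The extension rests on a factorisation property. Let $\Sigma$ be a marked surface over $S$, and let $c\subset\Sigma$ be a simple closed curve avoiding the marked points. Let $q\colon S\times X\to S$ be the projection, and let $P$ be the structure sheaf of the locus in $X\times(S\times X)$ where the two $X$-coordinates agree.

Attach a 2-handle to $\Sigma\times[0,1]$ along $c$, and colour its cocore by $P$. This is a bordism $h_c\colon\Sigma\to\Sigma_c$ over $S\times X$, where $\Sigma_c$ has two new marked points. It induces a morphism $q^*\zz_S(\Sigma)\to\zz_{S\times X}(\Sigma_c)$.

\begin{lemma}\label{lem:factor}
The adjoint morphism $\zz_S(\Sigma)\to q_*\zz_{S\times X}(\Sigma_c)$ is an isomorphism.
\end{lemma}
\begin{proof}
By the projection formula we may assume that $\Sigma$ is connected. We ignore powers of $\kappa$ and twists of $P$, which are invertible.

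Suppose that $c$ does not separate. Choose $H$ such that $c$ is the longitude of the last handle, so that $Y_H=Y\otimes\LL$. The 2-handle cancels that handle. In the resulting handlebody, the last red loop clasps a cup of colour $P$. By \eqref{eq:recipe} and Lemma~\ref{lem:modular}(iii), the adjoint morphism is induced by
\[
Y\otimes\LL\cong Y\otimes U\to Y\otimes q_*(P\otimes P^\vee).
\]
This is invertible by (A4).

Suppose that $c$ separates. Choose $H=H_1\natural H_2$ such that $c$ bounds the separating disc, and write $Y_H=Y_1\otimes Y_2$. Then $h_c\cup H=H_1\#H_2$. Pushed into $H$, the cocore is a cup between $Y_1$ and $Y_2$. By \eqref{eq:recipe}, $\zz_{S\times X}(h_c)=\delta\circ\Gamma(f)$, where
\[
f\colon Y_1\otimes Y_2\to(Y_1\otimes P^\vee)\otimes(P\otimes Y_2)
\]
is the evaluation of this cup in $\M$. It equals $1\otimes\coev_P\otimes1$, formed in the symmetric category, plus diagrams with chords.

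By Lemma~\ref{lem:vanish}, $\delta$ kills any term which ends with the action of $\g$ on $Y_1\otimes P^\vee$ or on $P\otimes Y_2$. So an uppermost chord endpoint on $Y_1$ can be traded, up to sign, for one on $P^\vee$. Likewise an uppermost endpoint on $Y_2$ can be traded for one on $P$. After moving all endpoints to the cup in this way we get
\[
\delta\circ\Gamma(f)=\big(1\otimes\Gamma(a\otimes1)\big)\circ\delta\circ\Gamma(1\otimes\coev_P\otimes1),
\]
where $a$ is $1_P$ plus terms of positive degree. Thus $a$ is invertible, and the claim follows from Lemma~\ref{lem:duality}.
\end{proof}

\begin{theorem}\label{thm:circle}
Parts (i) and (ii) of the Theorem in the introduction hold.
\end{theorem}
\begin{proof}
We construct $\zz_X$ on $\Bord_{3,2,1}$ if $X$ is proper, and on $\Bord^{\rm nc}_{3,2,1}$ otherwise. All circles with $p_1$-structure are equivalent, so we take the objects to be finite sets $B$ of copies of one circle. Fix $p_1$-structures on an incoming cap, an outgoing cap, and the 2-handle which creates these two caps.

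We will construct a symmetric monoidal pseudo double functor. The vertical morphisms are bijections of finite sets in the source and isomorphisms of varieties in the target. They have companions, namely permuted cylinders and structure sheaves of graphs. By \cite{WS}, such a double functor induces a symmetric monoidal 2-functor.

\emph{Objects, surfaces and bordisms.} Put $\zz_X(B)=X^B$. For a surface $\Sigma\colon B\to B'$ take $S=X^{B}\times X^{B'}$. For $j\in B\sqcup B'$ let $P_j$ be the structure sheaf of $\{x=x_j\}\subset X\times S$. Cap off each boundary circle $j$ by a disc with a marked point of colour $P_j$, with opposite signs for incoming and outgoing circles. Call the result $\widehat\Sigma$, and set
\[
\zz_X(\Sigma)=K_\Sigma:=\zz_S(\widehat\Sigma).
\]
For a 3-bordism $W$ with corners, fill each vertical boundary cylinder by a solid cylinder whose axis has colour $P_j$. Call the result $\widehat W$, and set $\zz_X(W)=\zz_S(\widehat W)$. By Theorem~\ref{thm:wilson} these assignments respect vertical composition, disjoint union and relabelling of circles.

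The canonical bundle of $X$ is trivial and $2n$ is even, so $P_j^\vee\cong P_j$ in $\D(X\times S)$. The supports of the $P_j$ meet transversally in the small diagonal. This gives the formula for connected surfaces in (i).

\emph{Horizontal composition.} Let $\Sigma'\colon B'\to B''$, and let $q$ be the projection $X^B\times X^{B'}\times X^{B''}\to X^B\times X^{B''}$. Attach a 2-handle with cocore colour $P_j$ along each circle $j\in B'$. This gives a bordism
\[
h\colon\widehat{\Sigma'\circ\Sigma}\to\widehat\Sigma\sqcup\widehat{\Sigma'}.
\]
The adjoint of its value is a morphism
\[
\phi\colon K_{\Sigma'\circ\Sigma}\to q_*(K_{\Sigma'}\otimes K_\Sigma)=K_{\Sigma'}\circ K_\Sigma .
\]
It is invertible by Lemma~\ref{lem:factor}, applied to one circle at a time.

Two morphisms into a push-forward agree if their adjoints do. The associator and the monoidal structure of $\Var$ are given by base change and the projection formula, which are compatible with passing to adjoints. So the coherence of $\phi$ follows from three equalities of bordisms.
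\begin{itemize}
\item For horizontally composable $W$ and $W'$, we have $h\circ\widehat{W'\circ W}=(\widehat W\sqcup\widehat{W'})\circ h$. The diffeomorphism slides each handle along the cylinder over its attaching circle, where all structures are products. This gives naturality.
\item For three composable surfaces, the two families of handles are disjoint and can be attached in either order. This gives associativity.
\item The bordism $h$ for a disjoint union is the disjoint union of the bordisms $h$. This gives monoidality.
\end{itemize}

\emph{Units.} The kernel $K_1$ of an identity cylinder is isomorphic to the unit kernel, so convolution with it is an equivalence. Hence there is a unique isomorphism $u$ from $K_1$ to the unit kernel such that
\[
K_1\cong K_{1\circ1}\xrightarrow{\ \phi\ }K_1\circ K_1\xrightarrow{\ 1\circ u\ }K_1
\]
is the identity. Apply $u$ to the middle factor in the associativity identity for $(1,1,\Sigma)$ and cancel $K_1$. This gives the left unit axiom for $\Sigma$. Its case $\Sigma=1$ and the triple $(\Sigma,1,1)$ give the right unit axiom in the same way. By uniqueness, $u$ is compatible with disjoint unions and relabelling. This completes the construction.

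\emph{Necessity of properness.} In $\Bord_{3,2,1}$ the disc $S^1\to\varnothing$ is left adjoint to the disc $\varnothing\to S^1$, with a 2-handle as unit and a 3-handle as counit. Both discs have kernel $\OO_X$. So if $\zz_X$ extends, then $\Gamma\colon\D(X)\to\D(\mathrm{pt})$ has the right adjoint $V\mapsto V\otimes\OO_X$.

For perfect $E$, the unit $E\to\Gamma(E)\otimes\OO_X$ factors through $V\otimes\OO_X$ for a finite-dimensional $V\subset\Gamma(E)$. By adjunction the identity of $\Gamma(E)$ factors through $V$, so $\Gamma(E)$ is finite-dimensional. A non-proper variety contains a closed affine curve, as one sees from a compactification. The structure sheaf of this curve gives a contradiction.
\end{proof}

\begin{example}
Mapping cylinders with $p_1$-structure form a central extension of the mapping class group by $\Z$. This extension acts on $\HH^\bullet(X,\LL^{\otimes g})$, with a generator of $\Z$ acting by $\kappa$. A Dehn twist about the meridian of a handle changes the framing of its red loop. Up to a power of $\kappa$, it therefore acts on that factor $\LL=U^\vee$ by the transpose of multiplication with $e^{\pm C/2}$.

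For proper $X$ with $n>0$, the partition function of $S^1\times\Sigma_g$ with a product structure is the superdimension $\chi(X,\LL^{\otimes g})$. By Riemann--Roch this equals $\chi(\OO_X)$ for $g=0$, the topological Euler characteristic for $g=1$, and zero for $g\geqslant2$.
\end{example}

\begin{example}
For $X=T^*\C^n$ we find
\[
\zz_X(\Sigma_g)\cong(\C\oplus\C[1])^{\otimes2ng}\otimes\C[a_1,\dots,a_n,x_1,\dots,x_n],
\]
as in \cite[Prop.\,3.5]{BCR}. The pair of pants gives the tensor product of complexes of modules over this polynomial ring, as in \cite[Sect.\,3.2.2]{BCR}. Theorem~\ref{thm:circle} adds the maps between these objects for all 3-bordisms in $\Bord^{\rm nc}_{3,2,1}$. Here $d_+$ is a constant with $d_+^2=(-1)^n$. For even $n$ we can choose the square root in Section~\ref{sec:slides} so that $d_+=1$, and take $\kappa=1$. Then the theory does not depend on $p_1$-structures.
\end{example}

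\subsection{Truncation and extension to the point}\label{sec:point}

Let $\mathcal B$ be the oriented bordism 2-category of points, 1-manifolds and surfaces. For a closed oriented 1-manifold $T$, let $F(T)$ be the set of isomorphism classes in $\D(X^{\pi_0T})$. The isomorphism class of $K_\Sigma$ does not depend on the $p_1$-structure. So convolution with $K_\Sigma$ makes $F$ a functor from oriented two-dimensional bordisms to sets. It is lax symmetric monoidal under $\boxtimes$. For parallel 1-morphisms $\alpha,\beta$ of $\mathcal B$, let $\bar\alpha\cup\beta$ be the closed 1-manifold obtained by gluing them along their endpoints.

\begin{proposition}\label{prop:point}
There is a symmetric monoidal 2-category $\mathcal C_X$ with the objects and 1-morphisms of $\mathcal B$, whose set of 2-morphisms $\alpha\to\beta$ is $F(\bar\alpha\cup\beta)$. There is a symmetric monoidal 2-functor $\mathcal B\to\mathcal C_X$ which is the identity on objects and 1-morphisms and sends a surface $\Sigma$ to the class of $K_\Sigma$, with corners smoothed.
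\end{proposition}
\begin{proof}
Define a 2-morphism $\alpha\to\beta$ to be a class of triples $(T,e,\Sigma)$. Here $T$ is a closed 1-manifold, $e\in F(T)$, and $\Sigma\colon T\sqcup\alpha\to\beta$ is a 2-morphism of $\mathcal B$. We think of $\Sigma$ as a surface with holes, jointly labelled by $e$. For every bordism $\Theta\colon T\to T'$ we identify
\[
\big(T,\,e,\,\Sigma\cdot(\Theta\sqcup1_\alpha)\big)\sim\big(T',\,F(\Theta)(e),\,\Sigma\big).
\]
Vertical, horizontal and monoidal composition are given by composing the surfaces, uniting the holes, and applying $\boxtimes$ to the labels. They are well defined because $F$ is lax symmetric monoidal. The coherence cells are those of $\mathcal B$, without holes. The axioms, including naturality, are diffeomorphisms of glued surfaces, and these persist in the presence of holes.

Every $\Sigma$ is the union of a collar of $\bar\alpha\cup\beta$ and a bordism $\Theta\colon T\to\bar\alpha\cup\beta$, which is unique up to diffeomorphism. Hence $(T,e,\Sigma)\mapsto F(\Theta)(e)$ is a bijection from classes of triples to $F(\bar\alpha\cup\beta)$. The required 2-functor is the inclusion of the surfaces without holes.
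\end{proof}

To compare with \cite{BCR}, consider their theory $\zz_n$. Duals and adjoints identify 2-morphisms $\zz_n(\alpha)\to\zz_n(\beta)$ with 2-morphisms from the unit to $\zz_n(\bar\alpha\cup\beta)$. By Kn\"orrer periodicity these are classes of $\Z_2$-graded complexes on one copy of $T^*\C^n$ per circle. So, up to conventions on gradings and finiteness, $\mathcal C_X$ is the analogue for $X$ of the part of their 2-category spanned by the 1-morphisms in the image of $\zz_n$.

\appendix
\section{Two computations with the diagonal}\label{app}

Let $P=\OO_\Delta$ on $X\times X$, and let $r\colon\OO_{X\times X}\to P$ be the restriction. The Koszul resolution shows that $\mathcal Ext^j(P,\OO)$ is $\det T_X$ for $j=2n$ and zero otherwise. Thus $\Ext^{2n}(P,\OO)=\HH^0(X,\det T_X)$. Let $\gamma\colon P\to\OO_{X\times X}$ be the morphism of degree $2n$ which corresponds to $(\sigma^{-1})^n$.

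\begin{proof}[Proof of Proposition~\ref{prop:frob}]
By the K\"unneth formula, $\Gamma(E)\otimes\Gamma(F)$ is the push-forward of $E\boxtimes F$ from $X\times X\times S$ to $S$. Likewise $\Gamma(E\otimes F)$ is the push-forward of $(E\boxtimes F)\otimes P$. The product $\mu$ is induced by $r$, and we let $\delta$ be induced by $\gamma$.

(F1). Exchanging the factors acts by $-1$ on the normal bundle of the diagonal. This has determinant $(-1)^{2n}=1$, so $\delta$ is cocommutative. On $X^3$, both sides of the coassociativity identity are induced by $\gamma_{12}\otimes\gamma_{23}$. Both sides of the remaining identity are induced by $\gamma_{12}\otimes r_{23}$.

(F2). By (A4) there is a unique $\ell\colon\one\to U$ with $\ell_P=r\gamma$. Since $r\gamma$ factors through $\OO_{X\times X}$, naturality of $\rho$ gives $\rho_P\circ(1\otimes\ell_P)=0$. By (A4) again, $x\ell=0$ for $x\in\g$. As a morphism from $\one$, the element $\ell$ is invariant under the adjoint action, so also $\ell x=0$.

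In the Koszul resolution, $r$ induces an isomorphism $\mathcal Ext^{2n}(P,\OO)\to\mathcal Ext^{2n}(P,P)$ between the two copies of $\det T_X$. This gives the claim about $\ell$ modulo $\n$.

Let $\lambda\colon U\to\one$ be the projection to the top summand, and let $\epsilon$ be the counit. The pairing $\lambda(uu')$ is perfect modulo $\n$, hence perfect. Any $\ell'$ with $\g\ell'=0$ satisfies $\lambda(u\ell')=\epsilon(u)\lambda(\ell')$, so it is determined by $\lambda(\ell')$. Now $\g\bar\ell=0$, and $\lambda(\bar\ell)=\lambda(\ell)$ because $2n$ is even. Therefore $\bar\ell=\ell$.

(F3). The composite $\mu\delta$ is induced by $1_{E\boxtimes F}\otimes\ell_P$. First push forward along the first copy of $X$; this is the functor $\Gamma'$ for the base $X\times S$. In the cocommutative Hopf algebra $U$ we have
\[
1\otimes u=\sum\Delta(u_{(2)})\,(\overline{u_{(1)}}\otimes1).
\]
By Lemma~\ref{lem:vanish}, the diagonal action of $U$ on $E\otimes P$ becomes the counit after applying $\Gamma'$. Hence
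\[
\Gamma'(1_E\otimes\ell_P)=\Gamma'(\bar\ell_E\otimes1_P).
\]
Under the natural isomorphism $\Gamma'(E\otimes P)\cong E$, this is $\bar\ell_E=\ell_E$. Tensoring with $F$ and pushing forward to $S$ gives (F3).

(F4). Let $X$ be proper, and let $\int$ be a Serre trace. The morphism $(\int\otimes1)\circ\delta_{\one,E}$ is induced by the composite
\[
\OO_X=\mathrm{pr}_{2*}P\xrightarrow{\ \gamma\ }\mathrm{pr}_{2*}\OO_{X\times X}[2n]\xrightarrow{\ \int\ }\OO_X,
\]
which is a constant. It corresponds to $\gamma\neq0$ under Grothendieck duality for $\mathrm{pr}_2$, so it is non-zero. Rescale $\int$ to make it $1$.
\end{proof}

\begin{lemma}\label{lem:duality}
In the notation of Section~\ref{sec:circle}, let $Y_1,Y_2$ be perfect complexes on $X\times S$. The morphism
\[
\Gamma(Y_1\otimes Y_2)\to q_*\big(\Gamma(Y_1\otimes P^\vee)\otimes\Gamma(P\otimes Y_2)\big)
\]
adjoint to $\delta\circ\Gamma(1\otimes\coev_P\otimes1)$ is invertible.
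\end{lemma}
\begin{proof}
Rescaling $\delta$ by a unit does not affect the claim. Work on $X^3$, with the third factor as the parameter, and write $P_{ij}$ for the partial diagonals. Our morphism is obtained by tensoring with $Y_1\boxtimes Y_2$ and pushing forward a morphism
\[
\psi\colon P_{12}\to q_*(P_{13}^\vee\otimes P_{23})\cong P_{12}^\vee
\]
on $X^2$. By adjunction, $\psi$ corresponds to
\[
P_{12}\otimes P_{13}\cong P_{12}\otimes P_{23}\xrightarrow{\ \gamma_{12}\otimes1\ }P_{23}.
\]
Now $P_{23}$ is the direct image of $\OO$ under the section $x_3=x_2$ of $q$. Applying adjunction along this section shows that $\psi$ is the transpose of
\[
P_{12}\otimes P_{12}\to P_{12}\xrightarrow{\ \gamma\ }\OO,
\]
where the first map is the multiplication. So $\psi$ sends $1$ to the generator $\gamma$ of the only non-zero cohomology sheaf of $P_{12}^\vee$. Hence it is an isomorphism.
\end{proof}

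\end{document}
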